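# Tsen's theorem for meromorphic functions of finite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the field of meromorphic functions of finite order on the complex plane is $C_1$. More generally, a form of degree $d$ in more than $d$ variables with meromorphic coefficients has a non-trivial zero whose Nevanlinna characteristic is polynomially bounded in terms of the radius and the characteristics of the coefficients. No smoothness is assumed. The proof combines a theorem of Minkowski type for analytic discs, deduced from the Calabi–Yau theorem, with a quantitative gluing procedure along rational curves.

## Introduction

In the 1930s, Tsen showed that a form of degree $d$ in $N>d$ variables with coefficients in $\mathbf C(z)$ has a non-trivial zero [Ts]. Lang called such fields $C_1$, and added to the list the field of germs of meromorphic functions at a point [La]. Tsen's proof is a count: one looks for polynomials of large degree and finds more unknown coefficients than equations. For transcendental functions on the whole plane, both numbers are infinite. A weaker property is classical there: by a theorem of M. Artin, the field of meromorphic functions on an open Riemann surface has trivial Brauer group (see [Gu]).

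The transcendental functions met in practice, such as $e^z$, $\Gamma$, $\zeta$ and the elliptic functions, are of finite order: their characteristic $T(r)$ is bounded by a power of $r$. Cornalba and Griffiths asked how far the existence theorems of Stein theory hold within this class [CG]. For equations of low degree, the closest results we know are approximation theorems. Gournay obtained a Runge theorem by grafting rational curves [Go], following Donaldson [Do]. Du, Guo and Xie recently proved that maps from open Riemann surfaces lift, with approximation, along smooth projective morphisms with rationally connected fibres [DGX]. Their analytic theorem allows no singular fibres and gives no bound on growth.

In this text, we show that **the field of meromorphic functions of finite order is $C_1$**. To our knowledge, this was not known. We prove more precisely that if the coefficients of a form of degree $d$ in $N>d$ variables have characteristic at most $T(r)$, then the form has a non-trivial zero of characteristic at most
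$$\bigl(r+T(Cr)\bigr)^{C}$$
for large $r$, where $C$ depends only on $d$ and $N$. For non-singular forms of finite order, we also show that local zeros can be approximated by global zeros of finite order. The method does not preserve the order: coefficients of order $\rho$ give a zero of order at most $C\max(1,\rho)$.

The count of coefficients is replaced by a comparison of volumes. Given circled star-shaped subsets of $\mathbf C^N$ indexed by the unit circle, we find an analytic disc whose boundary lies in them and whose centre escapes any prescribed set of the same kind and of smaller volume. For convex sets, this is a known consequence of Berndtsson's form of Prékopa's theorem ([Bn], [CE], [AW]). We need it for neighbourhoods of a singular cone, and we obtain it by a second variation at an almost extremal disc. Beraldo recently used a second variation in finite dimension to prove Lang's conjecture on non-real function fields [Be].

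We apply this to a weight whose mass concentrates on a log canonical centre of the hypersurface. The idea of passing from a singular hypersurface to a rationally connected subvariety is due to Kollár [Ko] and Hogadi–Xu [HX]. We obtain a zero on each large disc, lying on this subvariety. These zeros are unrelated to one another, and we join them by rational curves along thin strips, using sprays as in Oka theory [Gr].

The text is organised as follows. Section 1 collects elementary estimates and three classical theorems. Section 2 contains the theorem on analytic discs. In Section 3 we construct the log canonical centre, and in Section 4 the local zeros. Section 5 is devoted to gluing. The main theorem and its corollaries are proved in Section 6.

## 1. Background

We fix integers $N>d\ge 1$. We write $\mathbf P=\mathbf P^{N-1}(\mathbf C)$, with its Fubini–Study probability measure $\mu$. A form $G$ defines a function $[G]=|G(v)|/|v|^{\deg G}$ on $\mathbf P$. For a tuple of forms $Q=(Q_j)$ we put $[Q]=\sum_j[Q_j]$. The unit disc is $\mathbf D$, and $\int_{\partial\mathbf D}$ denotes the mean value on the unit circle.

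Every affine variety $V$ is given with a closed embedding in some $\mathbf C^m$, and we set $\|v\|=2+|v|$. A morphism $\varphi$ satisfies $\|\varphi(v)\|\le\|v\|^C$ for some constant $C$. If $\varphi$ is finite, then also $\|v\|\le\|\varphi(v)\|^C$.

**Lemma 1.1.** *Let $V$ and $S$ be smooth affine varieties and $(\pi,x):V\to S\times\mathbf A^n$ an étale morphism. There is an integer $C$ with the following properties.*

*i) For $v\in V$ and $u\in\mathbf C^n$ with $|u|\le\|v\|^{-C}$, there is a point $v\oplus u\in V$ above $(\pi(v),x(v)+u)$. It depends holomorphically on $(v,u)$, and*
$$v\oplus0=v,\qquad |v\oplus u-v\oplus u'|\le\|v\|^C\,|u-u'|.$$

*ii) Two distinct points $v,v'$ with the same image satisfy $|v-v'|\ge\|v\|^{-C}$.*

*Proof.* The vector fields $\partial/\partial x_i$ lift to $V$ and extend to polynomial vector fields $\xi_i$ on $\mathbf C^m$. These are bounded by a power of $\|v\|$ on the unit ball around $v$. We define $v\oplus u$ by the flow at time one of $\sum u_i\xi_i$, and i) follows from Cauchy's estimates.

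The diagonal is open and closed in $V\times_{S\times\mathbf A^n}V$. Hence some polynomial $J$ equals $0$ on it and $1$ on its complement. If $|v-v'|\le1$, the mean value inequality gives $1=|J(v,v')-J(v,v)|\le\|v\|^C|v-v'|$. ∎

We also need Weierstrass preparation in one variable, with bounds.

**Lemma 1.2.** *Let $\phi$ be holomorphic on the disc $D(a,4\rho)$, with $|\phi|\le e^H$ and $|\phi(a)|\ge e^{-H}$. Then $\phi$ has at most $3H$ zeros $a_j$ in $D(a,2\rho)$, and*
$$|\phi(z)|\ge e^{-5H}\prod_j\frac{|z-a_j|}{2\rho}\qquad\text{on }D(a,\rho).$$

*Proof.* The first assertion is Jensen's formula. Put $\psi=\phi/\prod_j\frac{z-a_j}{2\rho}$. The maximum principle gives $|\psi|\le e^H$, and $|\psi(a)|\ge e^{-H}$. Apply Harnack's inequality to $H-\log|\psi|$ on $D(a,2\rho)$. ∎

For a function $p$ on an open subset of $\mathbf C^N$, we denote by $\mathcal L_p(v)$ its Levi form at $v$, that is, the hermitian form with matrix $(\partial_i\bar\partial_jp)$.

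**Theorem 1.3 (Yau [Ya]).** *Let $f$ be a smooth positive function on $\mathbf P$ with $\int f\,d\mu=1$. There is a smooth function $u$ on $\mathbf P$ such that $p(v)=|v|^2e^{u(v)}$ is strictly plurisubharmonic on $\mathbf C^N\setminus\{0\}$ and $\det\mathcal L_p=e^{Nu}f$.*

The usual statement provides a Kähler form $\omega_u=\omega+i\partial\bar\partial u$ with $\omega_u^{N-1}=f\omega^{N-1}$, where $\omega=i\partial\bar\partial\log|v|^2$. To pass to the form above, note that $i\partial\bar\partial p=p\,(\omega_u+i\partial\log p\wedge\bar\partial\log p)$. Since $\omega_u^{N-1}$ has top degree on $\mathbf P$, we get
$$(i\partial\bar\partial p)^N=Np^N\,\omega_u^{N-1}\wedge i\partial\log|v|^2\wedge\bar\partial\log|v|^2,$$
which we compare with the case $u=0$.

**Theorem 1.4 (Wiener–Masani [WM]).** *Let $(W_z)_{z\in\partial\mathbf D}$ be a measurable family of hermitian forms on $\mathbf C^N$, bounded above and below by positive multiples of the standard one. There is a bounded holomorphic map $\Gamma:\mathbf D\to GL_N(\mathbf C)$, with bounded inverse, such that $W_z(v)=|\Gamma(z)v|^2$ almost everywhere. In particular $\log|\det\Gamma(0)|^2=\int_{\partial\mathbf D}\log\det W_z$.*

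**Theorem 1.5 (Borwein–Preiss [BP]).** *Let $J\ge0$ be a continuous function on a Hilbert space, let $\eta>0$, and let $s_1$ satisfy $J(s_1)<\eta^3$. There are a convergent sequence $(w_i)$ and weights $t_i\ge0$ of sum $1$ such that $J+\eta\sum_i t_i\|\cdot-w_i\|^2$ attains its minimum at a point within distance $\eta$ of $s_1$.*

## 2. A Minkowski theorem for analytic discs

Functions on $\mathbf P$ are regarded as functions on $\mathbf C^N\setminus\{0\}$.

**Theorem 2.1.** *Let $(z,v)\mapsto f_z(v)$ and $g$ be positive continuous functions on $\partial\mathbf D\times\mathbf P$ and on $\mathbf P$ respectively, and let $\varepsilon>0$. There is a bounded holomorphic map $s:\mathbf D\to\mathbf C^N$, with $|s|=1$ almost everywhere on $\partial\mathbf D$ and $s(0)\ne0$, such that*
$$2N\log\frac1{|s(0)|}+\log\frac{g(s(0))}{\int g\,d\mu}\ \le\ \int_{\partial\mathbf D}\log\frac{f_z(s(z))}{\int f_z\,d\mu}+\varepsilon .$$

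*Proof.* By uniform approximation, we may assume that $g$ and the $f_z$ are smooth and that $z\mapsto f_z$ is a step function. We may also assume that all of them have integral $1$. Theorem 1.3 associates with them functions $p_z=|v|^2e^{u_z}$ and $q=|v|^2e^{u}$.

On the Hardy space $\mathcal H=H^2(\mathbf D,\mathbf C^N)$, put
$$E(s)=\int_{\partial\mathbf D}p_z(s(z)),\qquad \kappa=\sup_{s\ne0}\frac{q(s(0))}{E(s)} .$$
The number $\kappa$ is positive and finite, because $E$ is comparable to the square of the norm. The function $J(s)=\kappa E(s)-q(s(0))$ is non-negative and takes arbitrarily small values on $\{E=1\}$. Apply Theorem 1.5 at such a point, and let $s$ be the minimiser it provides. Both $E$ and $s\mapsto q(s(0))$ are Lipschitz on bounded sets, so
$$\frac{q(s(0))}{E(s)}\ge\kappa-O(\eta).\tag{1}$$
In particular $s(0)\neq0$ for small $\eta$, and $s\ne0$ almost everywhere on the circle.

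Let $\sigma\in\mathcal H$ be bounded. Average the minimised function over the points $s+te^{i\theta}\sigma$, subtract its value at $s$, divide by $t^2$ and let $t\to0$. The functions $p_z$ are finite in number and homogeneous of degree $2$, so their gradients are uniformly Lipschitz and dominated convergence applies. Writing $W_z=\mathcal L_{p_z}(s(z))$, we get
$$\mathcal L_q(s(0))(\sigma(0))\le\kappa\int_{\partial\mathbf D}W_z(\sigma(z))+\eta\int_{\partial\mathbf D}|\sigma|^2\le(\kappa+O(\eta))\int_{\partial\mathbf D}W_z(\sigma(z)).$$
Here we used that the forms $W_z$ are bounded above and below independently of $z$ and $s$.

Take $\sigma=\Gamma^{-1}e$, where $\Gamma$ is given by Theorem 1.4 and $e\in\mathbf C^N$. The last integral is then $|e|^2$. Comparing determinants gives
$$\log\det\mathcal L_q(s(0))\le N\log\kappa+O(\eta)+\int_{\partial\mathbf D}\log\det W_z,$$
that is,
$$Nu(s(0))+\log g(s(0))\le N\log\kappa+O(\eta)+\int_{\partial\mathbf D}\bigl(Nu_z(s)+\log f_z(s)\bigr).$$
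On the other hand, (1) and Jensen's inequality give
$$\log\kappa\le\log|s(0)|^2+u(s(0))-\int_{\partial\mathbf D}\bigl(\log|s|^2+u_z(s)\bigr)+O(\eta).$$
When we combine the two, the functions $u$ and $u_z$ cancel:
$$2N\Bigl(\int_{\partial\mathbf D}\log|s|-\log|s(0)|\Bigr)+\log g(s(0))\le\int_{\partial\mathbf D}\log f_z(s)+O(\eta).$$
It remains to take $\eta$ small and to divide $s$ by the outer function whose boundary modulus is $|s|$. ∎

**Remark 2.2.** The volume of $\{v:|v|^{2N}\le f_z(v)\}$ is proportional to $\int f_z\,d\mu$. Suppose that the geometric mean of these volumes exceeds the volume of $\{|v|^{2N}\le g(v)\}$. After multiplication by an outer function, the theorem gives a disc with boundary in the first sets and centre outside the last. This is the statement of the introduction.

## 3. Log canonical centres

Let $\mathcal F$ be the vector space of forms of degree $d$ in $N$ variables. We write $F_b$ for the form corresponding to $b\in\mathcal F$. Let $B\ne\{0\}$ be an irreducible closed subvariety of $\mathcal F$, with function field $L$ and generic form $F_L$. We refer to [KM] for singularities of pairs. A *log canonical place* is a divisor of discrepancy $-1$ on some birational model.

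**Proposition 3.1.** *There are a form $G$ over $L$ and a rational number $c>0$, with $c\deg G<N$, such that over $\bar L$ the pair $(\mathbf P^{N-1},c\operatorname{div}G)$ is log canonical and has exactly one log canonical place $E$. This place is defined over $L$. Its centre $Z$ is contained in $\{F_L=0\}$ and is geometrically irreducible and rationally connected.*

*Proof.* We use the standard tie-breaking argument. Let $\pi:Y\to\mathbf P^{N-1}_L$ be a projective log resolution of $\{F_L=0\}$ which is an isomorphism over the complement. Write
$$\pi^*\operatorname{div}F_L=\sum m_iE_i,\qquad K_Y=\pi^*K_{\mathbf P}+\sum a_iE_i,$$
with smooth prime divisors $E_i$. Put $c_0=\min(a_i+1)/m_i\le1$.

There are rational numbers $e_i>0$ such that $\pi^*\mathcal O(1)-\sum e_iE_i$ is ample. Ampleness being open, we may take the ratios $e_i/m_i$ pairwise distinct. For a large and divisible $k$, Bertini's theorem gives a form $G_1$ of degree $k$ with $\pi^*\operatorname{div}G_1=E'+k\sum e_iE_i$, where $E'$ is smooth and $E'+\sum E_i$ has normal crossings.

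Among the $E_i$ that attain $c_0$, let $E$ be the one with the largest ratio $e_i/m_i=\theta$. For a small rational $\eta>0$, set
$$D=(c_0-\eta\theta)\operatorname{div}F_L+\frac\eta k\operatorname{div}G_1=c\operatorname{div}G .$$
Then $\deg D\le d+\eta<N$. In $\pi^*D-\sum a_iE_i$, the coefficient of $E$ is $1$ and all the others are smaller than $1$.

Let us now work over $\bar L$. The non-klt locus of $D$ is $Z=\pi(E)$. It is connected by Nadel vanishing [Lz, Theorem 9.4.8], since $-(K_{\mathbf P}+D)$ is ample. The fibres of $E\to Z$ are connected by the Kollár–Shokurov theorem [KM, Theorem 5.48]. Thus $E$ is connected and smooth, hence irreducible, and it is the only log canonical place.

Kawamata's subadjunction theorem [Ka, Theorem 1] applies to the minimal centre $Z$. For small rational $\varepsilon>0$, it gives an effective divisor $D_Z$ such that $(Z,D_Z)$ is klt and
$$K_Z+D_Z\sim_{\mathbf Q}(K_{\mathbf P}+D+\varepsilon\,\mathcal O(1))|_Z.$$
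So $-(K_Z+D_Z)$ is ample. By Zhang's theorem [Zh], a klt pair with this property is rationally connected. ∎

Put $n=\dim Z$. Choose a tuple of forms $Q$ defining $Z$. Choose a form $\Psi$ of positive degree such that $Z\setminus\{\Psi=0\}$ is non-empty and has an étale morphism $x$ to $\mathbf A^n$. We may assume that $G$, $Q$ and $\Psi$ have coefficients in $\mathbf C[B]$.

All these data spread out over a smooth dense open subset $B^\circ=\{\Delta\ne0\}$ of $B$, which we embed by $(b,1/\Delta(b))$. After shrinking $B^\circ$, the following holds for each $b\in B^\circ$:

- the set $Z_b=\{Q_b=0\}$ is irreducible, is contained in $\{F_b=0\}$, and is not contained in $\{\Psi_b=0\}$;
- the pair $(\mathbf P,c\operatorname{div}G_b)$ is log canonical with a single log canonical place, whose centre is $Z_b$.

Moreover, the variety
$$U=\{(b,v)\ :\ b\in B^\circ,\ v\in Z_b,\ \Psi_b(v)\ne0\}$$
is étale over $B^\circ\times\mathbf A^n$. We embed it in $\mathbf C^m$ by $b$, $1/\Delta(b)$ and the functions $v^\nu/\Psi_b(v)$ with $|\nu|=\deg\Psi$.

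**Remark 3.2.** If $F_L$ is non-singular, we may take $G=F_L$ and $c=1$. Then $Z$ is the whole hypersurface, and $\Psi$ may be chosen not to vanish at any given point of the scheme $Z$.

**Lemma 3.3.** *After shrinking $B^\circ$, there exist:*

*i) a regular function $\Theta$ on $U\times_{B^\circ}U$ that vanishes identically on no fibre over $B^\circ$;*

*ii) a finite étale cover $(p,q):W\to\{\Theta\neq0\}$;*

*iii) regular maps $A_j:W\to\mathbf C^m$ and $a_j:W\to\mathbf C$, for $0\le j\le e$, with $a_0$ and $a_e$ invertible, $A_0/a_0=p$ and $A_e/a_e=q$, such that*
$$\sigma(w,\lambda)=\frac{\sum A_j(w)\lambda^j}{\sum a_j(w)\lambda^j}$$
*lies in the fibre of $U$ through $p(w)$ whenever the denominator is non-zero.*

*Proof.* The variety $Z\times_LZ$ is irreducible. Over an algebraic closure of its function field, its two tautological points are the images of $0$ and $\infty$ under a rational curve in $Z$ (constant if $n=0$). Both points lie in $U$. So the coordinates of the curve are rational functions of $\lambda$ with no pole at $0$ or $\infty$, and we put them over a common denominator. They are defined over a finite extension, which we spread out to a finite étale cover. ∎

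We now measure how the singularity of $G$ concentrates along $Z$. For integers $k>1/c$, put $c_k=c-1/k$.

**Proposition 3.4.** *After shrinking $B^\circ$, the following holds.*

*i) There is a constant $C$ such that, for all $b\in B^\circ$ and all $k$,*
$$\int[G_b]^{-2c_k}\,e^{-k[Q_b]}\,d\mu\ \ge\ k\,\|b\|^{-C}.$$

*ii) For each $b\in B^\circ$, there are $\beta>0$ and $C_b$ such that, for all $k$,*
$$\int[G_b]^{-2c_k}\,[\Psi_b]^{-2\beta}\,d\mu\ \le\ C_b\,k .$$

*Proof.* i) Near the generic point of $E$, choose an affine open subset $Y'$ of the spread-out resolution, with étale coordinates $y_1,\dots,y_{N-1}$ over $B^\circ$ and $E\cap Y'=\{y_1=0\}$. We may arrange that $\pi$ maps $Y'$ into a standard affine chart and is injective off $E$. We may also arrange that, in this chart, the Jacobian of $\pi$ and the pull-back of $G$ are units times $y_1^{a_E}$ and $y_1^{m_E}$ respectively. Here $a_E+1=c\,m_E$. The pull-backs of the $Q_j$ are divisible by $y_1$.

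After shrinking $B^\circ$, some closed subvariety of $E\cap Y'$ is finite and surjective over $B^\circ$. So each $b$ lifts to a point $y\in E\cap Y'$ with $\|y\|\le\|b\|^C$.

Use $u\mapsto\pi(y\oplus u)$ as a chart on a polydisc of radius $\rho=\|b\|^{-C}$. On it, the units, their inverses and the inverse of the density of $\mu$ are bounded by a power of $\|b\|$. If $C$ is large, we also have $[Q_b]\le|u_1|/\rho$. The part of the integral where $|u_1|\le\rho/k$ is therefore at least a negative power of $\|b\|$ times
$$\int_{|u_1|\le\rho/k}|u_1|^{-2+2m_E/k}=\frac{\pi k}{m_E}\Bigl(\frac\rho k\Bigr)^{2m_E/k}.$$
This proves i), since $k^{1/k}$ is bounded.

ii) Compute the integral on a log resolution of $G_b\Psi_b$ on which the log canonical place appears. The form $\Psi_b$ has order zero along this place, so the corresponding local coordinate contributes $O(k)$, as above. Every other divisor has discrepancy $>-1$ for $c\operatorname{div}G_b$, hence also for $c\operatorname{div}G_b+\beta\operatorname{div}\Psi_b$ when $\beta$ is small. The other coordinates thus contribute a bounded factor. ∎

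---

*Until Theorem 6.2, we fix $B$, $B^\circ$ and the data of this section. We also fix a holomorphic map $\gamma:\mathbf C\to B$ and a point $z_0$ with $\gamma(z_0)\in B^\circ$. We put*
$$A(r)=r+\log\bigl(2+\max_{|z|\le r}|\gamma(z)|\bigr).$$
*The letter $C$ denotes constants that depend only on the algebraic data, and not on $\gamma$. For $H\ge2$, the notation $X\preccurlyeq H$ means $X\le H^C$.*

## 4. Local sections

Rectangles are open, with sides parallel to the axes. We write $K(r)$ for the square $(-r,r)^2$.

**Definition 4.1.** A **section** on an open set $\Omega\subset\mathbf C$ is a meromorphic map $s:\Omega\to\mathbf C^m$ such that, off a discrete set, $s(z)$ is a point of $U$ above $\gamma(z)$. It has **size at most $H$**, where $H\ge2$, if $\Omega\subset D(0,H)$ and
$$|P|\cdot\|s\|\le e^H\quad\text{on }\Omega$$
for some monic polynomial $P$ of degree at most $H$ with all its zeros in $D(0,H)$.

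**Proposition 4.2.** *For every large $r$, there is a section on $K(r+2)$ of size $\preccurlyeq A(9r)$.*

*Proof.* Write $A=A(9r)$ and $b(z)=\gamma(z_0+8rz)$. In this proof, $O(\cdot)$ may depend on $\gamma$, but not on $r$ or $k$. Jensen's formula for $\Delta\circ b$ gives $\int_{\partial\mathbf D}\log\|b(z)\|=O(A)$.

Let $\beta$ be given by Proposition 3.4 at $b(0)=\gamma(z_0)$. For $0<\varepsilon\le1/k$, put
$$f_z=\bigl([G_{b(z)}]^2+\varepsilon\bigr)^{-c_k}e^{-k[Q_{b(z)}]},\qquad g=\bigl([G_{b(0)}]^2+\varepsilon\bigr)^{-c_k}\bigl([\Psi_{b(0)}]^2+\varepsilon\bigr)^{-\beta}.$$
Fix $k$. By Proposition 3.4 and monotone convergence, we can choose $\varepsilon$ so small that
$$\log\int g\,d\mu-\int_{\partial\mathbf D}\log\int f_z\,d\mu\le O(A).$$
The two terms $\log k$ have cancelled.

Let $v_k$ be the disc given by Theorem 2.1 for these functions, with error term $1$. Put $h_k=-\log|v_k(0)|\ge0$. The function $\log\bigl(|G_b(v_k)|^2+\varepsilon|v_k|^{2\deg G}\bigr)$ is subharmonic and bounded above. Hence
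$$\int_{\partial\mathbf D}\log\bigl([G_b]^2(v_k)+\varepsilon\bigr)-\log\bigl([G_{b(0)}]^2(v_k(0))+\varepsilon\bigr)\ge-2h_k\deg G .$$
The inequality of Theorem 2.1 then yields
$$2(N-c\deg G)\,h_k+k\int_{\partial\mathbf D}[Q_b](v_k)-\beta\log\bigl([\Psi_{b(0)}]^2(v_k(0))+\varepsilon\bigr)\le O(A).$$
Since $N>c\deg G$, the first two terms are non-negative, and the third is bounded below. So each of them is at most $O(A)$.

We have $|v_k|\le1$. By Montel's theorem, a subsequence converges to a map $v$. The second term shows that $Q_b(v_k)\to0$ in $L^1(\partial\mathbf D)$, so $Q_b(v)$ vanishes identically. The other two show that $|\Psi_{b(0)}(v(0))|\ge e^{-O(A)}$.

Thus $v$ defines a section $s$ on $D(z_0,8r)$. It satisfies $\|s\|\le e^{O(A)}/|\phi|$, where $\phi=\Delta(\gamma)\Psi_\gamma(v)$. For large $r$, Lemma 1.2 applies to $\phi$ with $\rho=2r$ and $H=A^2$, and $D(z_0,2r)$ contains $K(r+2)$. This gives the bound on the size. ∎

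## 5. Gluing

We now pass from one section to another across a thin vertical strip, by running along the rational curves of Lemma 3.3 with parameter $\lambda=e^{\Lambda z}$.

**Theorem 5.1.** *Let $\alpha+2\le\alpha_1\le\alpha_2$, and let $I$ be an open interval of length greater than $2$. For $i=1,2$, let $s_i$ be a section of size at most $H$ on $(\alpha,\alpha_i)\times I$. Let $I'$ be $I$ shortened by $1$ at each end. There is a section $s$ on $(\alpha,\alpha_2)\times I'$, of size $\preccurlyeq H$, such that*
$$|s-s_1|\le e^{-H}\qquad\text{on }(\alpha,\alpha_1-1)\times I'.$$

*Proof.* We proceed in five steps.

• *Sprays.* Let $P_i$ be a polynomial as in Definition 4.1 for $s_i$. Let $C_0$ be the constant of Lemma 1.1 for $U$, and put $g_i=e^{-H}(e^{-H}P_i)^{C_0}$. Then $|g_i|\le e^{-H}\|s_i\|^{-C_0}$. For a holomorphic map $u$ to $\mathbf C^n$ with $|u|\le1$, set
$$s_i[u]=s_i\oplus g_iu .$$
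We have $|s_i[u]-s_i|\le e^{-H}$. So the difference extends holomorphically across the poles, and $s_i[u]$ is a section.

• *General position.* Put $\delta_0=1/(12H)$. Since $P_1P_2$ has at most $2H$ zeros, the rectangle $(\alpha_1-1,\alpha_1)\times I$ contains a vertical strip $S_0$ of half-width $\delta_0$ at distance at least $\delta_0$ from all of them. On $S_0$, we have $\log\|s_i\|\preccurlyeq H$ and $\bigl|\log|g_i|\bigr|\preccurlyeq H$.

Choose points $z_1,\dots,z_\ell$ along the axis of $S_0$, spaced by $\delta_0/4$ and stopping at a distance between $1/4$ and $1/3$ from its ends. Then $\ell\preccurlyeq H$. For constant vectors $u=(u_1,u_2)$, put
$$\theta_j(u)=\Theta\bigl(s_1[u_1](z_j),\,s_2[u_2](z_j)\bigr).$$

The fibres of $U\times_{B^\circ}U$ are smooth and irreducible, and $\Theta$ vanishes identically on none of them. So the derivatives of $\Theta$ in the étale coordinates have no common zero. By the Nullstellensatz, those of order at most some $k_0$ generate the unit ideal. Hence there is $M_0$, with $\log M_0\preccurlyeq H$, such that each $\theta_j$ is bounded by $M_0$ on the unit ball and its Taylor polynomial $\tau_j$ of order $k_0$ has a coefficient of modulus at least $1/M_0$.

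For polynomials of degree at most $k_0$ in $2n$ variables, the Mahler measure is comparable, up to a factor $C$, to the largest coefficient and to the maximum on the unit torus. It is also multiplicative. Given $0<\eta<1$, choose $\xi$ on the unit torus at which $\prod_j|\tau_j(\eta\xi)|$ is at least the Mahler measure of $\prod_j\tau_j(\eta\,\cdot)$. Then, for every $j$,
$$|\tau_j(\eta\xi)|\ge C^{-\ell}\eta^{k_0}/M_0 .$$
For small $\eta$, we also have $|\theta_j-\tau_j|(\eta\xi)\le CM_0\eta^{k_0+1}$. A suitable $\eta$, with $\log(1/\eta)\preccurlyeq H$, therefore gives a vector $u^0=\eta\xi$ such that $|u^0|\le1/2$ and $-\log|\theta_j(u^0)|\preccurlyeq H$ for all $j$. Put $s_i'=s_i[u_i^0]$.

• *Choice of the strip.* Apply Lemma 1.2 to $\Theta(s_1',s_2')$ on the discs $D(z_j,\delta_0)$, and shorten $I$ by $1/2$ at each end. The discs $D(z_j,\delta_0/4)$ now cover a strip of half-width $\delta_0/8$. The total number of zeros that occur in the lemma is $\preccurlyeq H$.

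Hence there is $\delta$, with $1/\delta\preccurlyeq H$, and a substrip
$$S=\{|\operatorname{Re}\zeta|<20\delta\},\qquad\zeta=z-\alpha_0,\quad\alpha_0\in\mathbf R,$$
at distance at least $\delta$ from these zeros. On $S$, we have $-\log|\Theta(s_1',s_2')|\preccurlyeq H$.

Since $S$ is simply connected, $(s_1',s_2')$ lifts to a holomorphic map $w:S\to W$. Since $W$ is finite over $\{\Theta\ne0\}$, there is $M$ with $\log M\preccurlyeq H$ such that, on $S$,
$$H,\quad 1/\delta,\quad \|s_i\|,\quad \|w\|,\quad |g_i|^{\pm1}\ \le\ M .$$

In $(\alpha,\alpha_2)\times I$, put $\Omega_-=\{\operatorname{Re}\zeta<-\delta\}$, $\Omega_+=\{\operatorname{Re}\zeta>\delta\}$ and $S_\pm=S\cap\Omega_\pm$. Every bounded holomorphic function $h$ on $S_\pm$ can be written
$$h=\mathcal A_\pm h-\mathcal B_\pm h,$$
where $\mathcal A_\pm h$ is holomorphic on $\Omega_\pm$ and $\mathcal B_\pm h$ is holomorphic on $S$. The operators $\mathcal A_\pm$ and $\mathcal B_\pm$ are linear, with norm at most $M^C$ for the uniform norms.

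Indeed, take a cut-off function $\chi$ of $\operatorname{Re}\zeta$ that passes from $0$ to $1$ between $-3\delta$ and $-2\delta$. Let $\psi$ be the Cauchy transform of $h\,\bar\partial\chi$ over $S_-$. It satisfies $|\psi|\le CH\delta^{-1}\sup|h|$. Put $\mathcal A_-h=\chi h-\psi$ and $\mathcal B_-h=(\chi-1)h-\psi$. The other side is symmetric.

• *Matching.* Let $\kappa$ be a large constant, to be fixed in terms of the algebraic data. In this step, the constants $C$ do not depend on $\kappa$. Put
$$\lambda(z)=M^{\kappa\zeta/\delta}.$$
Then $|\lambda|\le M^{-\kappa}$ on $S_-$, $|\lambda|\ge M^{\kappa}$ on $S_+$, and $|\lambda|\le M^{20\kappa}$ on $S$.

The pair $(x\circ p,\,x\circ q)$ gives étale coordinates on $W$ over $B^\circ$. So $w(z)\oplus t$ is defined for $t=(t_-,t_+)\in\mathbf C^{2n}$ with $|t|\le\rho=M^{-C}$. Since $a_0$ and $a_e$ are invertible, the point $\sigma(w\oplus t,\lambda)$ lies within $M^{C-\kappa}$ of $p(w\oplus t)$ on $S_-$, and of $q(w\oplus t)$ on $S_+$. Therefore
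$$x\bigl(\sigma(w\oplus t,\lambda)\bigr)=\begin{cases}x(s_1')+t_-+\epsilon_-(z,t)&\text{on }S_-,\\ x(s_2')+t_++\epsilon_+(z,t)&\text{on }S_+,\end{cases}$$
where $\epsilon_\pm$ is holomorphic and $|\epsilon_\pm|\le M^{C-\kappa}$.

Now let $t:S\to\mathbf C^{2n}$ be holomorphic with $|t|\le\rho/2$. Put
$$h_-=\epsilon_-(z,t(z))/g_1,\qquad h_+=\epsilon_+(z,t(z))/g_2,$$
and consider the map
$$t\longmapsto(g_1\mathcal B_-h_-,\ g_2\mathcal B_+h_+).$$
Its values have norm at most $M^{C-\kappa}$. By Cauchy's estimates, its Lipschitz constant is also at most $M^{C-\kappa}$. For large $\kappa$, it is a contraction of the ball. Let $t$ be its fixed point, and put $u_\pm=\mathcal A_\pm h_\pm$. Then $|t|$ and $|u_\pm|$ are at most $M^{C-\kappa}\le 1/2$, and
$$g_1u_-=t_-+\epsilon_-\ \text{ on }S_-,\qquad g_2u_+=t_++\epsilon_+\ \text{ on }S_+ .\tag{2}$$

Define
$$s=\begin{cases}s_1[u_1^0+u_-]&\text{on }\Omega_-,\\ \sigma(w\oplus t,\lambda)&\text{on }S,\\ s_2[u_2^0+u_+]&\text{on }\Omega_+.\end{cases}$$
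By (2), the first two expressions have the same image in $B^\circ\times\mathbf A^n$ on $S_-$. Both lie within $M^{C-\kappa}$ of $s_1'$. By Lemma 1.1 ii), they are equal if $\kappa$ is large. The same holds on $S_+$. We now fix $\kappa$. Then $s$ is a section, and $|s-s_1|\le e^{-H}$ on $\Omega_-$.

• *Size.* On $\Omega_-$ and $\Omega_+$, we have $\|s\|\le2\|s_1\|$ and $\|s\|\le 2\|s_2\|$ respectively. On $S$, the numerator of $\sigma(w\oplus t,\lambda)$ and its denominator $\phi$ are bounded by $M^C$. On the line $\operatorname{Re}\zeta=-2\delta$, the term $a_0$ dominates, so $|\phi|\ge M^{-C}$.

Apply Lemma 1.2 to $\phi$, with $\rho=4\delta$, at points of this line spaced by $\delta$. Once $I$ is shortened by a further $1/2$ at each end, the corresponding discs of radius $4\delta$ cover $\{|\operatorname{Re}\zeta|\le\delta\}$. The total number of zeros that occur is $\preccurlyeq H$. Let $P$ be the product of $P_1P_2$ and of the monic polynomial with these zeros. Then $\deg P\preccurlyeq H$ and $\log(|P|\cdot\|s\|)\preccurlyeq H$. ∎

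**Corollary 5.2.** *There is a constant $C_1\ge1$ with the following property. Let $r'\ge r\ge10$ with $r'$ large, and let $H\ge A(9r')$. For every section $s$ on $K(r)$ of size at most $H$, there is a section $s'$ on $K(r')$ of size at most $H^{C_1}$ such that $|s'-s|\le4e^{-H}$ on $K(r-3)$.*

*Proof.* Proposition 4.2 gives a section on $K(r'+2)$ of size $\preccurlyeq H$. Use its restrictions as the second section in Theorem 5.1 four times: towards the right, the left, the top and the bottom. After the first two steps, we have a section on $(-r'-2,r'+2)\times(-r+2,r-2)$. After the last two, we have a section on a rectangle containing $K(r')$. ∎

## 6. Tsen's theorem with growth conditions

Each use of Corollary 5.2 raises the size to a fixed power. We avoid accumulating these losses by taking the radii far enough apart.

**Proposition 6.1.** *Let $s_0$ be a section of finite size on $K(r_0)$, with $r_0\ge10$, and let $0<\varepsilon\le1$. There is a section $s$ on $\mathbf C$ such that $|s-s_0|\le\varepsilon$ on $K(r_0-3)$ and whose coordinates have characteristic $\preccurlyeq A(20r)$ for large $r$.*

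*Proof.* Choose a large $r_1\ge 2r_0$ such that $A(9r_1)$ exceeds the size of $s_0$. For $k\ge1$, put $H_k=A(9r_k)^{C_1}$. Let $r_{k+1}$ be the smallest number $\ge2r_k$ such that $A(9r_{k+1})\ge H_k$. Since $A$ is continuous and increasing,
$$A(9r_{k+1})=\max\bigl(A(18r_k),H_k\bigr)\le A(18r_k)^{C_1}.\tag{3}$$

Corollary 5.2 gives, by induction, sections $s_k$ on $K(r_k)$ of size at most $H_k$, with $|s_{k+1}-s_k|\le4e^{-r_{k+1}}$ on $K(r_k-3)$. These differences are holomorphic, and the sum of their bounds is at most $\varepsilon$ if $r_1$ is large. So the $s_k$ converge to a meromorphic map $s$ on $\mathbf C$. It is a section because $U$ is closed in $\mathbf C^m$.

Let $r$ be large, and choose $k$ with $r_{k-1}-3\le r<r_k-3$. On the disc $|z|\le r$, we have $|P|\cdot\|s\|\le2e^{H_k}$ for a monic polynomial $P$ of degree at most $H_k$. Each coordinate of $s$ thus has at most $H_k$ poles there. The mean of $\log^+(1/|z-a|)$ on a circle of radius at least $1$ is bounded independently of $a$ and of the radius. So the characteristic of each coordinate is $O(H_k\log r)$, which is at most $H_k^2$ for large $r$. By (3), $H_k\le A(20r)^{C_1^2}$. ∎

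We can now prove the main result.

**Theorem 6.2.** *There is a constant $C=C(d,N)$ with the following property. Let $F$ be a form of degree $d$ in $N>d$ variables whose coefficients are meromorphic functions on $\mathbf C$, and let $T(r)$ be the maximum of their characteristics. There are meromorphic functions $f_1,\dots,f_N$, not all zero, such that $F(f_1,\dots,f_N)=0$ and*
$$T(r,f_i)\le\bigl(r+T(Cr)\bigr)^C\qquad\text{for all large }r.$$

*Proof.* We may assume that $F\ne0$. By a theorem of Miles [Mi], a meromorphic function $f$ is a quotient of two entire functions of characteristic $O(T(C_2r,f)+1)$, where $C_2$ is an absolute constant. Clear denominators in this way, and use the inequality $\log\max_{|z|\le r}|g|\le3T(2r,g)$ for entire $g$. Then $F$ is given by a holomorphic map $\gamma:\mathbf C\to\mathcal F$ with $A(r)=O(r+T(2C_2r))$.

By noetherian induction, $\mathcal F\setminus\{0\}$ is covered by finitely many sets $B^\circ$ as in Section 3, chosen once for given $d$ and $N$. The Zariski closure of $\gamma(\mathbf C)$ is irreducible, and its generic point lies in one of them. Then $\gamma(\mathbf C)\subset B$, and $\gamma(z_0)\in B^\circ$ for some $z_0$.

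Propositions 4.2 and 6.1 provide a section $s$ on $\mathbf C$ with the required growth. It defines a meromorphic map $v$ to $\mathbf P$ with $F(v)=0$. Choose $j$ such that $v_j$ is not identically zero. The functions $f_i=v_iv_j^{\deg\Psi-1}/\Psi_\gamma(v)$ are coordinates of $s$, and they form the zero we want. ∎

**Corollary 6.3.** *The field $\mathcal M$ of meromorphic functions of finite order on $\mathbf C$ is $C_1$. A form of degree $d$ in $N>d$ variables with coefficients of order at most $\rho$ has a non-trivial zero of order at most $C(d,N)\max(1,\rho)$.*

The condition $N>d$ cannot be weakened. The form $X_1^d+zX_2^d+\dots+z^{d-1}X_d^d$ has no non-trivial zero, as one sees from orders of vanishing at $0$. Since such a form exists in every degree, the general results of [La] give the following statement.

**Corollary 6.4.** *Over $\mathcal M$, forms of degrees $d_1,\dots,d_k$ in more than $d_1+\dots+d_k$ variables have a common non-trivial zero. Every algebraic extension of $\mathcal M$ is $C_1$. This applies in particular to the field of meromorphic functions of finite order on a smooth connected affine curve.*

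For non-singular forms, we also obtain a Runge theorem.

**Corollary 6.5.** *Let $F$ be a non-singular form of degree $d$ in $N>d$ variables over $\mathcal M$. Let $v_0$ be a holomorphic map from a neighbourhood of a closed square to $\mathbf P$, with $F(v_0)=0$. Then $v_0$ is a uniform limit, on the square, of entire curves $v:\mathbf C\to\mathbf P$ of finite order with $F(v)=0$.*

*Proof.* After an affine change of variable, we may assume that $v_0$ is defined near the closure of $K(r_0)$ and that the given square lies in $K(r_0-3)$, with $r_0\ge10$. Clear denominators, and let $B$ be the Zariski closure of $\gamma(\mathbf C)$. By Remark 3.2, we can choose the data so that $v_0$ defines a section. This section has finite size on $K(r_0)$, and Proposition 6.1 applies.

The constant $1$ is a linear combination of the coordinates $v^\nu/\Psi_\gamma(v)$, with coefficients that are bounded on the square. So the vector of these coordinates stays away from zero, and uniform approximation of sections implies uniform approximation in $\mathbf P$. ∎

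**Remark 6.6.** The discs of Proposition 4.2 satisfy a bound that is linear in $A$. The loss of a power in Theorem 6.2 comes from the thin strips of Section 5. We do not know whether the meromorphic functions of order at most $\rho$ form a $C_1$ field for each fixed $\rho$. Nor do we know whether every smooth projective rationally connected variety over $\mathcal M$ has a point, since our construction of local sections uses a log canonical centre in projective space.
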